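\documentclass{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainA}{Main Theorem A}
\newtheorem*{mainB}{Main Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\partial_{\bar z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

\title[Lefschetz fibrations with few reducible fibers]{Hyperelliptic Lefschetz fibrations with few reducible fibers are holomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
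Siebert and Tian conjectured that a genus-$2$ Lefschetz fibration over the sphere is holomorphic if the proportion of reducible fibers among its singular fibers is below a universal constant. We prove this conjecture and its analogue for hyperelliptic fibrations of every genus. In the same range we classify genus-$2$ fibrations up to isomorphism, extending the genus-$1$ theorem of Kas and Moishezon. Both results follow from a theorem on braided curves with arbitrary singularities, which also applies to a class of simplified broken Lefschetz fibrations.
\end{abstract}

\maketitle

\section{Introduction}

Kas \cite{K1} and Moishezon \cite{M} showed that a non-trivial genus-$1$ Lefschetz fibration over $S^2$ is holomorphic and is determined by its number of singular fibers. Baykur and Kamada \cite{BK} and Hayano \cite{H1,H2} went on to classify the total spaces of genus-$1$ simplified broken Lefschetz fibrations. In genus $2$ this program meets an obstacle before any round singularity is present (cf.\ \cite{BS}), because Lefschetz fibrations need no longer be holomorphic \cite{OS}.

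The examples of \cite{OS} have many reducible fibers. Siebert and Tian \cite{ST2} proved that a genus-$2$ fibration with no reducible fiber is holomorphic if its monodromy is transitive on the six Weierstrass points. In the introduction to that paper they conjectured that a genus-$2$ fibration with $\mu$ singular fibers, $t$ of them reducible, is holomorphic whenever $t\le c\mu$, for a universal constant $c>0$. The results in this direction have been stable ones. Auroux \cite{A} showed that every genus-$2$ fibration becomes holomorphic after fiber sum with enough copies of a fixed fibration, and Kulikov and Kharlamov \cite{KK} proved a similar theorem for braids. To reach the conjecture, we find such summands inside the given fibration.

We prove the following two theorems.

\begin{mainA}
Let $g\ge2$. A hyperelliptic genus-$g$ Lefschetz fibration over $S^2$ with $\mu$ singular fibers, $t$ of them reducible, is isomorphic to a holomorphic one if $\mu\ge 6(2g+2)^5\,t$.
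\end{mainA}

Every genus-$2$ fibration is hyperelliptic, so the conjecture holds with $c=6^{-6}$.

\begin{mainB}
Let $\mu>10$ and $\mu\ge 6^6t$. The number of isomorphism classes of genus-$2$ Lefschetz fibrations over $S^2$ with $\mu$ singular fibers, $t$ of them reducible, is
\begin{itemize}
\item $2$ if $\mu+11t$ is divisible by $40$;
\item $1$ if $\mu+11t$ is divisible by $10$ but not by $40$;
\item $0$ otherwise.
\end{itemize}
\end{mainB}

\begin{rem}
We have not tried to optimize the constants, but a bound linear in $t$ is needed. The examples of \cite{OS} have $(\mu,t)=(16,4)$ and $b_1=1$. Untwisted fiber sums of copies of one of them still have $b_1=1$. They are therefore non-holomorphic, with $\mu=4t$ and $t$ arbitrarily large.
\end{rem}

In Section 2 we state Theorem \ref{braid}, a result on braid factorizations from which both theorems follow.

In Section 3 we study the branch curve as a pseudo-holomorphic curve, using the fibered almost complex structures and Weierstrass polynomials of \cite{ST2}. We deform curves by minimizing functionals, and we derive the Euler--Lagrange equation at a minimizer with arbitrary singularities. The treatment of cusps there is a version of Shevchishin's saddle point argument \cite{Sh1}.

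In Section 4 we show that the braid of a plane curve singularity has only one factorization into half twists. The induction is modeled on the local isotopy lemmas of \cite{ST2,Sh2}. For concurrent lines this statement is the braid form of the symplectic isotopy problem for smooth plane curves, which \cite{ST2} treats up to degree $17$, so we give a complete proof.

Section 5 contains the main new argument. Reducible fibers correspond to singular points of the branch curve that must be preserved. These can obstruct deformations, and the linear estimates then fail. We show that the failure is confined, on the sheets that we need to move, to $O(t)$ points of the base. Away from those points we force the curve to split off fibers, and each fiber gives a standard summand.

In Section 6 we prove the main theorems and give an application to broken fibrations.

\section{Preliminaries}

\subsection{Hurwitz systems}

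Lefschetz fibrations are over $S^2$, relatively minimal, and injective on the critical set. Two tuples in a group are \emph{strictly equivalent} if they are related by elementary transformations $(x,y)\mapsto(y,y^{-1}xy)$. They are \emph{equivalent}, written $\sim$, if simultaneous conjugation is also allowed. For $g\ge2$, isomorphism classes of fibrations correspond to equivalence classes of Hurwitz systems \cite{K2}. A tuple with central product is strictly equivalent to its conjugate by any element of the subgroup that it generates \cite{A}.

\subsection{Systems of braids}

Let $B_d$ and $\bar B_d$ be the braid groups of the plane and of the sphere. A \emph{half twist} is a conjugate of $\sigma_1$. The full twist $\Delta^2$ has order two in $\bar B_d$ for $d\ge3$.

A \emph{germ} $G$ is a set of $d$ distinct Puiseux polynomials $\hat w_i(z)$ with non-negative exponents, invariant under monodromy around $z=0$. The \emph{sheets} $\hat w_i$ with a common value at $0$ form a \emph{cluster}. Let $\gamma(G)$ be the braid over a small circle. Let $r(G)$ be the least integer with $r(G)-1\ge\ord(\hat w_i-\hat w_j)$ for all $i\ne j$.

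Fix finitely many \emph{special points} $q\in\C$ and a germ $G_q$ for each. Put
\[
r_q=r(G_q),\qquad \tau=\sum_q r_q,\qquad \theta(z)=\prod_q(z-q)^{r_q}.
\]

\begin{defn}
A \emph{system} is a tuple consisting of half twists and one labeled conjugate of each $\gamma(G_q)$, whose product is a power of $\Delta^2$. It is \emph{spherical} if it lies in $\bar B_d$ and \emph{affine} if it lies in $B_d$. Its \emph{weight} $k$ is the number of half twists plus the exponent sums of the $\gamma(G_q)$.
\end{defn}

We realize systems by families
\[
P(z,w)=a_0(z)w^d+a_1(z)w^{d-1}+\dots+a_d(z),\qquad z\in\C .
\]
The roots $w_i(z)\in\PP$ are the \emph{sheets}, and $\delta=a_0^{2d-2}\prod_{i\neq j}(w_i-w_j)$ is the discriminant.

\begin{defn}
A \emph{model of type $(n,N)$}, where $n,N\ge0$, is a smooth family $P$ with the following properties.
\begin{enumerate}[(a)]
\item $a_0$ is a monic polynomial of degree $N$. Its roots, called \emph{poles}, are not special.
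\item Near $\infty$, $P$ is holomorphic and $w_i=\alpha_iz^n+O(|z|^{n-1})$ with distinct $\alpha_i$.
\item Near a special point $q$, $P$ is holomorphic and $w_i=\hat w_i(z-q)+o(|z-q|^{r_q-1})$, where the $\hat w_i$ are the sheets of $G_q$.
\item The zeros of $a_0\delta$ other than the special points are simple, and $P$ is holomorphic near them.
\end{enumerate}
\end{defn}

The braid monodromy of a model is a spherical system, or an affine one if $N=0$. It has product $\Delta^{2n}$ and weight
\begin{equation}\label{weight}
k=(d-1)(2N+nd).
\end{equation}
Condition (c) is linear in $P$. Indeed, by Lagrange interpolation and Rouch\'e's theorem it is equivalent to
\begin{equation}\label{linear}
P(z,\hat w_i)=o(|z-q|^{r_q-1})\prod_{j\ne i}(\hat w_i-\hat w_j)\qquad\text{for all }i .
\end{equation}
This depends only on $P$ modulo $\theta^d$, and it fixes the order of $\delta$ at $q$.

\begin{thm}\label{braid}
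Let $d\ge4$ and $k\ge 2d^5\tau$.
\begin{enumerate}[(1)]
\item Spherical systems of weight $k$ that fix no strand are equivalent if they have the same product.
\item All affine systems of weight $k$ are equivalent.
\end{enumerate}
Each of these systems has a model with polynomial coefficients.
\end{thm}

\subsection{Existence of models}

\begin{lem}\label{model}
An affine system has a model of type $(n,0)$. A spherical system that fixes no strand has a model. A spherical system with a model of type $(n,N)$, $n\ge2$, also has one of type $(n-2,N+d)$.
\end{lem}

\begin{proof}
The first statement follows by gluing local pieces. In the same way, a spherical system with product $\Delta^{2\varepsilon}$, $\varepsilon\in\{0,1\}$, is realized by a surface $C$ in the Hirzebruch surface $\mathbb F_\varepsilon$ that is holomorphic over neighborhoods of the critical values \cite[\S1]{ST1}. Choose an almost complex structure that makes $C$ and the projection pseudo-holomorphic, and that is standard on the fibers and over those neighborhoods. It is tamed by a K\"ahler form \cite[\S1]{ST2}.

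The class of a section of square $-\varepsilon$ has non-zero Gromov--Witten invariant \cite{G,MS}. It is therefore represented by a pseudo-holomorphic section together with some fibers. This section has square $-n\le0$. It is not a component of $C$, so it meets $C$ positively. After a small perturbation the intersections are transverse, positive and in regular fibers. Take it as the section $w=\infty$. An isotopy then gives (a)--(d).

For the last statement, choose a small disk over which the sheets are constant, and replace the section $w=\infty$ there by the graph of a steep linear function. This raises its square by $2$ and adds $d$ positive intersections.
\end{proof}

Let $I=(\sigma_1,\dots,\sigma_{d-1},\sigma_{d-1},\dots,\sigma_1)$. This is the spherical system of a generic curve $zP_1(w)+P_2(w)=0$. It has trivial product and generates $\bar B_d$, so all its conjugates are strictly equivalent.

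\begin{lem}\label{raise}
If a spherical system $\F$ has a model of type $(n,N)$, then $\F\cdot I^d$ has a model of type $(n+2,N)$.
\end{lem}

\begin{proof}
Multiply the sheets by $(z-z')(z-z'')$ and smooth the two new ordinary $d$-fold points. This gives a model of type $(n+2,N)$ for $\F\cdot T$, where $T$ is the system of a smooth curve in $\mathbb F_2$ disjoint from the negative section. Such a curve is cut out of a quadric cone by a surface of degree $d$. Under the deformation of $\mathbb F_2$ to a smooth quadric it becomes a smooth curve of bidegree $(d,d)$. That curve is a smoothing of $d$ constant sections and $d$ fibers, so $T\sim I^d$.
\end{proof}

\section{Pseudo-holomorphic curves}

We use two standard facts \cite{HLS,MS}. The first is the similarity principle: if $|\db f|\le C|f|$ on a connected domain and $f\not\equiv0$, then the zeros of $f$ are isolated and have holomorphic leading terms. The second concerns a real-linear Cauchy--Riemann operator with bounded coefficients on a line bundle $L$ over a closed connected Riemann surface $\Sigma$. It is Fredholm from $W^{1,4}$ to $L^4$, injective if $\deg L<0$, and surjective if $\deg L>\deg K_\Sigma$.

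\subsection{Curves}

Let $\Omega\subset\C$ be compact with non-empty interior. Let $\mathcal H$ be the Hilbert space of functions $b\in H^{d+20}(\C^2,\C)$ supported in $\Omega\times\C$.

\begin{defn}
Let $b\in\mathcal H$. A \emph{$b$-curve} is a continuous family $P$ of polynomial growth, holomorphic outside $\Omega$, such that $a_0$ is a monic polynomial with no root in $\Omega$, the zeros of $\delta$ are isolated, and away from the zeros of $a_0\delta$ the sheets satisfy
\begin{equation}\label{CR}
\db w=b(z,w).
\end{equation}
It \emph{contains a fiber} if $P(z_0,\cdot)=0$ for some $z_0$.
\end{defn}

Every model is a $b$-curve: define $b$ along the sheets by \eqref{CR} and extend it smoothly. For any $b$-curve, put $R=1+\max_{l\ge1}\sup_\Omega|a_l|^{1/l}$. Then
\begin{equation}\label{coeff}
|\db a_l|\le CR^{l-1},\qquad |\db\delta|\le C|\delta|,
\end{equation}
where $C$ depends only on $d$, on a bound for $\|b\|$, and on bounds for $|a_0|^{\pm1}$ on $\Omega$.

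\begin{lem}\label{basic}
\begin{enumerate}[(1)]
\item Let $P_\nu$ be $b_\nu$-curves, with $\|b_\nu\|$ bounded, coefficients locally bounded, and a fixed number of poles lying in a compact set disjoint from $\Omega$. Then a subsequence converges, weakly in $b$ and locally uniformly in $P$. If the limit has polynomial growth and $\delta\not\equiv0$, it is a $b$-curve.
\item Near a point that is not a pole, the braid of each cluster of a $b$-curve is the braid of a germ.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{coeff} the coefficients are equicontinuous, and the inequality for $\delta$ passes to the limit. So the limiting $\delta$ has isolated zeros. Away from them the sheets converge uniformly and \eqref{CR} persists.

(2) This is a simple case of \cite{MW}. Let the point be $0$. By the similarity principle on a cyclic cover, each $w_i-w_j$ is asymptotic to a non-zero multiple of some $z^{\rho}$. For each exponent $\rho$ that occurs, let $c_{i,\rho}$ be the average of $\lim z^{-\rho}(w_i-w_j)$ over those $j$ for which the limit is finite. Then the $\hat w_i=\sum_\rho c_{i,\rho}z^\rho$ form a germ, and $(\hat w_i-\hat w_j)/(w_i-w_j)\to1$. Linear interpolation identifies the two braids.
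\end{proof}

\subsection{The first variation}

Let $P$ be a $b$-curve containing no fiber. Its sheets define a branched cover $\pi:\Sigma\to\PP$, where $\Sigma$ is a closed and possibly disconnected Riemann surface. On $\Sigma$ the function $w$ is single valued, and it satisfies \eqref{CR} across the ramification points. We write $z$ for $\pi$. The linearized equation is
\[
Dv:=\db v-b_wv-b_{\bar w}\bar v=\dot b .
\]

We minimize subject to \emph{local conditions}. These are imposed at a finite set $Q\subset\PP\setminus\Omega$ containing $\infty$ and the poles. At each $q\in Q$ they consist of finitely many affine conditions on the Taylor coefficients of $a_1,\dots,a_d$. At $\infty$ we use Laurent coefficients, with a fixed bound on the growth. The polynomial $a_0$ is fixed, or depends smoothly on finitely many real parameters.

A \emph{variation} is a pair $(\dot b,v)$ with $\dot b\in\mathcal H$ and $Dv=\dot b$ away from finitely many points, such that:
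\begin{itemize}
\item $v\,dz$ is locally bounded as a $1$-form on $\Sigma\setminus\pi^{-1}(Q)$;
\item near $\pi^{-1}(Q)$ we have $v=-\dot P/P_w$, with $\dot P$ tangent to the local conditions.
\end{itemize}
Thus $v$ may have a pole of order $m-1$ at a ramification point of index $m$.

Fix a closed disk $A$ disjoint from $\Omega\cup Q$. Let $E$ be a smooth function of $b$, of the restrictions $a_l|_A\in L^2(A)$, of the parameters of $a_0$, and of finitely many Taylor coefficients at $Q$. A variation changes $a_l$ by a function that is holomorphic near $A$, so $dE(\dot b,v)$ is defined.

\begin{prop}\label{EL}
If $(b,P)$ is a local minimum of $E$ among the pairs satisfying the local conditions, then $dE$ vanishes on every variation.
\end{prop}

\begin{proof}
\emph{Step 1: a manifold of competitors.}
Choose small disks $D_q$ around the points of $Q$, with no zero of $a_0\delta$ in $D_q\setminus\{q\}$. At each ramification point $x$ not over $Q$, write $\pi=\pi(x)+\zeta^m$. We perturb $\pi$ to $\pi+\chi T(\zeta)$, where $\chi$ is a cutoff function and $T$ is a small polynomial of degree less than $m$.

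Consider tuples $(b,T,w,(P_q))$. Here $w$ is a function of class $C^{d+10,1/2}$ on the part of $\Sigma$ outside the disks, and $P_q$ is a holomorphic family on $D_q$, of the same class up to the boundary, satisfying the local conditions. We require that $w$ solve \eqref{CR} for the perturbed projection, and that its boundary values be the roots of $P_q$. Every such tuple near the given one defines a competitor.

The linearization of these equations is onto. A mismatch along the circles can be removed by a cutoff. Moreover, any holomorphic function on $\pi^{-1}(D_q)$ vanishing to high order over $q$ has the form $-\dot P_q/P_w$, by Lagrange interpolation. So it suffices to solve $Dv-\dot b=g$ on $\Sigma$ with $v$ vanishing to prescribed orders at finitely many points. An element of the cokernel solves the adjoint equation and is orthogonal to every $\dot b$. It therefore vanishes on an open subset of each component, and hence everywhere.

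The solutions thus form a $C^2$ Banach manifold $\mathcal M$, on which $E$ has a local minimum. The same argument gives tangent vectors with any prescribed $\dot T$. It also gives one with $\dot T=0$ and $\dot w=\zeta+O(|\zeta|^2)$ at a given $x$.

\emph{Step 2: induction on the pole order.}
Variations with no poles at the ramification points outside $\pi^{-1}(Q)$ are tangent to $\mathcal M$, so $dE$ kills them. Fix $x$ and $1\le j\le m-1$. Suppose that $dE$ kills the variations whose only such pole is at $x$ and has order less than $j$. On variations with $v=c\zeta^{-j}+o(|\zeta|^{-j})$ and no other such pole, $dE$ is then a real-linear function $L(c)$. It suffices to show that every $c$ occurs and that $L=0$.

Put $f=(\pi,w)$. Translate so that $f(x)=0$, and subtract $b(0)\bar z$ from $w$ so that $b(0)=0$. Let $\ell\le m$ be the vanishing order of $f$. Since $\partial_{\bar\zeta}w=O(|\zeta|^{\ell+m-1})$, we have
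\[
f=e\zeta^\ell+e'\zeta^{\ell+1}+O(|\zeta|^{\ell+2}),\qquad e\neq0 .
\]
A vector field $\xi=(\xi_1,\xi_2)$ along $f$ displaces the sheets by
\[
\nu(\xi)=\det(\partial_\zeta f,\xi)/\pi'-b\,\bar\xi_1 .
\]
If $j\le m-\ell$, then $e$ is vertical. Tangent vectors with $\dot T$ a multiple of $\zeta^{m-\ell-j}$ then realize every $c$, and $L=0$.

Otherwise $j=m-\ell+i$ with $1\le i\le \ell-1$. For $y\in\C$, let $Y$ be the real vector field with $Y\zeta=y\zeta^{-i}$. The field $\chi Yf$ is bounded and is an infinitesimal reparametrization away from $x$. By elliptic regularity it is a tangent vector to $\mathcal M$, with $\dot b=0$ and zero displacement. By Step 1 there is also a tangent vector $\xi$ with $\det(e,\partial_\zeta\xi(0))\ne0$, and the linearized equation gives $\partial_{\bar\zeta}\xi(0)=0$.

Take a family $f(s,s')$ in $\mathcal M$ with $f_s=\xi$ and $f_{s'}=\chi Yf$ at the origin, in which $\pi$ changes only near $x$. Let $V(s,s')$ be the displacement of the sheets at fixed $z$. Since $V_{s'}=0$, the second derivatives $V_{ss'}$ and $V_{s's'}$ solve the linearized equation. The chain rule gives, near $x$,
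\[
V_{ss'}=\nu(f_{ss'}-Y\xi),\qquad V_{s's'}=\nu(f_{s's'}-YYf).
\]
The terms $\nu(f_{ss'})$ and $\nu(f_{s's'})$ are $O(|\zeta|^{\ell-m})$. The expansion of $f$ shows that $\nu(YYf)$ begins with a multiple of $y^2\zeta^{2\ell-1-2i-m}$, and this exponent is at least $-j$. Hence
\[
V_{ss'}=\kappa y\zeta^{-j}+o(|\zeta|^{-j}),\qquad V_{s's'}=\kappa'y^2\zeta^{-j}+o(|\zeta|^{-j}),
\]
where $\kappa\ne0$ and $\kappa'$ do not depend on $y$.

The arguments of $E$ have zero first derivative in $s'$. So $E_{ss'}=L(\kappa y)$ and $E_{s's'}=L(\kappa'y^2)$. The latter is non-negative for all $y$, and is therefore zero. A semidefinite Hessian with $E_{s's'}=0$ has $E_{ss'}=0$. Thus $L=0$.
\end{proof}

\begin{rem}\label{immersed}
At a smooth curve we always have $\ell=1$, so every variation is tangent to $\mathcal M$. If $D$ is onto, the implicit function theorem then applies with $b$ fixed.
\end{rem}

\section{Factorizations of algebraic braids}

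Call a cluster \emph{rigid} if all factorizations of its braid into half twists are strictly equivalent.

Let $P$ be a $b$-curve whose clusters over $\Omega$ are rigid. Assume that it satisfies (c) at the special points, if there are any, and that these lie outside $\Omega$. We define \emph{the system of $P$} by resolving the other zeros of $\delta$. At a zero in $\Omega$ we use the unique factorization for each cluster. At a zero outside $\Omega$ we use a small generic holomorphic perturbation of $P$. The choice does not matter: the small perturbations form a convex set, and the non-generic ones form a proper analytic subset of it. The two recipes agree when both apply.

\begin{lem}\label{cont}
If such curves $P_\nu$ converge locally uniformly to such a curve $P$, then for large $\nu$ they have the same system as $P$ over any given disk on whose boundary $\delta\ne0$.
\end{lem}

\begin{proof}
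Work over a small disk around a zero of the discriminant of $P$. If the zero lies in $\Omega$, then $P_\nu$ splits according to the clusters of $P$, and each part gives a factorization of a rigid braid. If the zero is special, the discriminant of $P_\nu$ has no other zero nearby. In the remaining case $P_\nu$ is a small holomorphic perturbation of $P$.
\end{proof}

\begin{prop}\label{rigid}
Every cluster is rigid.
\end{prop}

\begin{proof}
View the cluster as a germ $G$ with $d$ sheets $\hat w_i$, all vanishing at $0$. The case $d\le2$ is trivial, so let $d\ge3$. By induction, clusters whose braids have smaller exponent sum are rigid. Rescale $z$ so that the sheets are distinct for $0<|z|\le1$. There are no special points in this proof.

Call a $b$-curve with $a_0=1$ \emph{nearby} if its sheets over $|z|\ge1$ are $\hat w_i+V_i$, where $V$ is a holomorphic function on that part of the normalization of $G$ and $\sup|V|\le\eta$. Fix $\eta$ so small that, over the unit circle, all nearby curves lie in a convex set of families without multiple roots. Their systems over the unit disk can then be compared up to strict equivalence. All holomorphic nearby curves have the same system $\F_0$. Write $V=h+O(1/|z|)$, where $h\in\C^d$ records the terms with exponents in $(-1,0]$.

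Call a nearby curve \emph{degenerate} if a single cluster over the unit disk carries the whole exponent sum. Such a cluster contains all the sheets, because any two strands of $\gamma(G)$ are linked. If it lies at $(z_1,w_1)$, then $\Sigma$ is a union of spheres $\zeta^m=z-z_1$. Non-degenerate curves have a system, by Lemma \ref{basic} and the induction hypothesis.

Let $\F$ be any factorization of $\gamma(G)$ into half twists. For small $\epsilon$, realize it by a smooth curve that agrees with $G$ outside the bidisk $|z|,|w|\le\epsilon$. This is a $b_0$-curve with $b_0$ supported in the bidisk. Put $\Omega=\{|z|\le\epsilon\}$.

\emph{Step 1: choice of $h$.}
Consider degenerate $sb_0$-curves with $0\le s\le1$. Fix $(s,z_1,w_1)$ and require only that $V$ be bounded at infinity. On each sphere the linearized equation is then a Cauchy--Riemann operator of degree $-1$, which is invertible. So these curves lie in a manifold of real dimension $5$. Since $2d>5$, their values of $h$ form a set of measure zero.

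Variations that fix $h$ have $v\,dz$ a section of $K_\Sigma$ with simple poles over $\infty$, and $D$ is onto for this bundle. By Remark \ref{immersed}, every small $h$ is attained by a nearby $b_0$-curve with system $\F$. Fix such an $h$, with $|h|<\epsilon$, outside the set of measure zero.

\emph{Step 2: minimization.}
Minimize
\[
E=s+\Lambda\|b-sb_0\|^2
\]
over $s\in[0,1]$ and non-degenerate nearby $b$-curves with this $h$ and with system $\F$. On $\{E\le1\}$ the coefficients are bounded, by \eqref{coeff} and Cauchy's formula. For large $\Lambda$ there is no degenerate curve with $E\le1$, by Step 1 and Lemma \ref{basic}. The minimum is therefore attained.

Suppose that a minimizer has $\sup|V|<\eta$. By Lemma \ref{cont}, Proposition \ref{EL} applies to it. Since $D$ is onto, $\dot b$ is arbitrary, so $b=sb_0$. Varying $s$ alone now gives $s=0$. The curve is holomorphic and $\F=\F_0$.

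Otherwise let $\Lambda\to\infty$. We obtain an $sb_0$-curve $P_\epsilon$ with system $\F$ and $\sup|V|=\eta$.

\emph{Step 3: the limit $\epsilon\to0$.}
The $P_\epsilon$ are holomorphic outside the bidisks and are bounded by the maximum principle. Over $\C\setminus\{0\}$ a subsequence converges to a holomorphic nearby curve $P'$, which extends over $0$. It has $\sup|V|=\eta$ and $V=O(1/|z|)$. It is not degenerate at $z_1=0$, for then $V$ would be holomorphic on the whole normalization of $G$ and so would vanish. Hence the clusters of $P'$ over $0$ are rigid.

Choose small disjoint closed disks in the $w$-plane around $0$ and around the roots of $P'(0,\cdot)$, and let $U$ be their complement. Over the boundary of a small disk $D'$ around $z=0$, the sheets of $P_\epsilon$ avoid $U$. On the part of $P_\epsilon$ over $D'$, the map $w:w^{-1}(U)\to U$ is then proper, holomorphic and bounded, so its domain is empty. Thus $P_\epsilon$ splits over $D'$ according to the clusters of $P'$. Elsewhere both curves are holomorphic. As in Lemma \ref{cont}, we get $\F=\F_0$.
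\end{proof}

\section{Splitting off fibers}

\subsection{Size and multipliers}

Fix a model of type $(n,N)$ with system $\F$. After an isotopy it is a $b_0$-curve, where $\Omega$ avoids the poles, the special points and a disk $A$. Call a $b$-curve \emph{admissible} if it satisfies (a)--(c) with the same $\alpha_i$ and has system $\F$. By Section 4, the last requirement is open and closed. Define the \emph{size}
\[
S=\Big(1+\sum_{l=1}^d\|a_l/a_0\|_{L^2(A)}^{2d!/l}\Big)^{1/(2d!)} .
\]
Integrals over $\Sigma$ are taken with respect to the area form of the $z$-plane.

\begin{lem}\label{size}
Suppose that $\|b\|$ is bounded and that the poles lie in a fixed compact set disjoint from $\Omega\cup A$. Then $|a_l|\le CS^l$ on each compact set. Moreover $dS(v)=\re\int gv$, where $g$ is supported over $A$ and $|g|\le C$.
\end{lem}

\begin{proof}
The function $a_l$ is the sum of a polynomial of degree at most $N+ln$ and the Cauchy transform of $\db a_l$. By \eqref{coeff}, $|a_l|\le C(S^l+R^{l-1})$ on compact sets, and hence $R\le CS$. Over $A$ the sheets are $O(S)$, so the variation of $a_l/a_0$ is $\sum_iO(S^{l-1})v_i$. Differentiating $S$ gives the second claim.
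\end{proof}

In particular, bounds on $\|b\|$ and $S$ define a compact set of admissible curves.

Suppose that $P$ contains no fiber. A displacement $v$ with $a_0$ fixed corresponds to
\[
\dot P=-a_0\sum_iv_i\prod_{j\ne i}(w-w_j).
\]
The function $|a_0|\prod(1+|w_j|)$ is locally bounded. So, at a pole $z_0$,
\begin{equation}\label{tangent}
\dot P\text{ is holomorphic if $v$ is meromorphic and }v=o\big((1+|w|)/|z-z_0|\big).
\end{equation}

Let $\mathcal W$ be the space of $v$ for which $v\,dz/\theta$ is a $W^{1,4}$ section of $K_\Sigma\otimes\pi^*\OO(n+1-\tau)$. Solutions of $Dv=\dot b$ in $\mathcal W$ are variations that respect (a)--(c). We may enlarge $\mathcal W$ by finitely many cut-off polar parts over the poles. Let $L$ be a linear functional of these polar parts.

Suppose that $\re\int gv+L(v)$ vanishes on $\ker D$, where $g$ is bounded and supported over $A$. Since $D$ is Fredholm, there is a \emph{multiplier} $u$ with
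\begin{equation}\label{mult}
\re\int u\,Dv=\re\int gv+L(v)\qquad\text{for all }v .
\end{equation}
By elliptic regularity, $\theta u$ is a continuous section of $\pi^*\OO(\tau-n-1)$. It is holomorphic away from $\Omega\cup A$, and
\begin{equation}\label{adjoint}
|\db u|\le C\|b\|\,|u|+|g| .
\end{equation}

When $\tau>n$ the multiplier can be arbitrarily large. The next lemma shows that its large values separate from the others, except near a few points.

\begin{lem}\label{gap}
Let $\pi_\nu:\Sigma_\nu\to\PP$ be branched covers of degree $d$, and let $\rho\ge0$. Let $u_\nu$ be $W^{1,4}$ sections of $\pi_\nu^*\OO(\rho)$ with $|\bar\partial u_\nu|\le C(1+|u_\nu|)$, for fixed metrics on $\PP$ and $\OO(\rho)$. After passing to a subsequence, there is a set $Z$ of at most $d\rho$ points with the following property. For every compact $K\subset\PP\setminus Z$ there are $B$ and $B_\nu\to\infty$ such that $|u_\nu|$ takes no value in $[B,B_\nu]$ over $K$ for large $\nu$.
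\end{lem}

\begin{proof}
We omit the index $\nu$. Let $e_0=1,e_1,\dots,e_d$ be the elementary symmetric functions of the values of $u$, and put $E_l=\sup|e_l|$. Along a subsequence there is an $r$ such that $E_l=o(E_r)$ for $l<r$ and $E_l=O(E_r)$ for $l>r$. If $r=0$, then $u$ is bounded and we are done. Otherwise choose $x\to\infty$ so slowly that
\[
E_lx^{r-l}=o(E_r)\qquad\text{for all }l\ne r .
\]

Let $m_l(z)$ be the product of the $l$ largest among the $|u_i(z)|$. Comparing the roots of a polynomial with its coefficients gives
\[
m_lx^{d-l}\le\prod_i\max(x,|u_i|)\le C\max_j|e_j|x^{d-j}\le\big(C|e_r|+o(E_r)\big)x^{d-r}.
\]
Hence $m_r\le C|e_r|+o(E_r)$ and $m_{r-1}=o(E_r)$. Therefore
\[
|\bar\partial e_r|\le C(m_r+m_{r-1})\le C|e_r|+o(E_r).
\]
A subsequence of $e_r/E_r$ converges uniformly to a non-zero section $f$ of $\OO(r\rho)$ with $|\bar\partial f|\le C|f|$. By the similarity principle, its zero set $Z$ has at most $r\rho$ points.

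On $K$, the ratio $|e_r|/E_r$ is bounded below. So for a large constant $B$ and $B\le|X|\le x$, the term $e_rX^{d-r}$ dominates the polynomial $\prod(X-u_i)$. There is no root in this range.
\end{proof}

\subsection{Models with large $n$}

\begin{prop}\label{hol}
If $n\ge\tau$, there is an admissible curve with $b=0$ and with the same $a_0$ as the model.
\end{prop}

\begin{proof}
Fix $a_0$, and fix the non-zero values of $a_1$ at the poles, so that no curve contains a fiber. For $0<\lambda\le1$, minimize $E=\|b\|+\lambda S$. The minimum is attained by Lemma \ref{size}, and $\|b\|$ is bounded independently of $\lambda$.

Suppose that $b\neq0$ for a sequence $\lambda\to0$. By Proposition \ref{EL}, $dS$ vanishes on the kernel of $D$ in $\mathcal W$. Let $u$ be a multiplier for $dS$. Since $n\ge\tau$, we may regard $\theta u$ as a function on $\Sigma$ that vanishes over $\infty$. Lemma \ref{gap} with $\rho=0$ shows that $\theta u$ is uniformly bounded along a subsequence, because it has a zero on every component.

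The operator $D$ is onto, so there is a $v\in\mathcal W$ with $Dv=b$. Proposition \ref{EL} and \eqref{mult} give
\[
0=dE(b,v)=\|b\|+\lambda\re\int ub\ \ge\ (1-C\lambda)\|b\| .
\]
This is impossible for small $\lambda$.
\end{proof}

\subsection{Models with many poles}

\begin{prop}\label{split}
Let $d\ge4$, $\tau\ge1$ and $N\ge d^4\tau$. Then $\F\sim\F'\cdot I$, where $\F'$ has a model of type $(n,N-1)$.
\end{prop}

\begin{proof}
It suffices to find an admissible curve that contains a fiber, say $P=(z-z_0)P'$. Indeed, $P$ is holomorphic near $z_0$. We may resolve it there by first perturbing $P'$, then moving the fiber to a regular value, and then smoothing the fiber. The last step contributes $I$, and the resolved $P'$ gives the required model.

To produce a fiber we bring $d+1$ poles together, and then push the pole order of every sheet down to at most $1$.

\emph{Step 1: preparation.}
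Choose
\[
1+d\tau\Big(1+\frac{d(d+1)}2\Big)
\]
disjoint groups of $d+1$ poles each. This is possible because $N\ge d^4\tau$. Move each group onto its own segment, avoiding $A$, the special points, the other poles and the zeros of $\delta$. Approximate $a_1,\dots,a_d$ on the segments by polynomials, as in \cite{R}. This makes the model holomorphic near the segments without changing its system.

After a diffeomorphism of the base, we have disjoint closed round disks $D_j$, disjoint from $\Omega$, $A$ and the special points, each with $d+1$ poles in its interior. When working in $D_j$ we center the coordinate $z$ there.

\emph{Step 2: a sequence of minimization problems.}
We proceed in rounds. Each round starts from an admissible $b_0$-curve and a set of \emph{active} disks, and minimizes
\[
E=\Phi(S)+M\sum_{j\text{ active}}\phi_j+\Lambda\|b-b_0\|^2 .
\]
Here $M$ is large, and $\Lambda$ exceeds the initial value of the first two terms. Thus $\|b-b_0\|\le1$ at a minimizer, whatever $M$ is. Poles outside the active disks are kept fixed.

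In the first round all disks are active and $\Phi=\log S$. The poles in $D_j$ are required to be $s_jz_{j,0},\dots,s_jz_{j,d}$ with $0\le s_j<1$. The $z_{j,i}$ are fixed interior points of $D_j$, chosen so that the initial curve has this form. Put $\phi_j=s_j/(1-s_j)$.

The later rounds are indexed by the numbers $p=i/l$ with $1\le l<i\le d+1$, taken in decreasing order. In round $p$ we fix $a_0$, which vanishes to order $d+1$ at the center of each active disk. There we impose
\begin{equation}\label{slope}
\ord a_l\ge d+1-lp\qquad(1\le l\le d).
\end{equation}
This says that all sheets are $O(|z|^{-p})$. Let $c_l$ be the coefficient of $z^{-lp}$ in $a_l/a_0$. Put
\[
\beta=\frac1{d(d+1)},\qquad \Phi=S^\beta,\qquad \phi_j=\Big(\sum_l|c_l|^{2d!/l}\Big)^{\beta/(2d!)} .
\]
Then $\phi_j$ is comparable to $\max_i\lim_{z\to0}|z^pw_i|^\beta$.

In every round the minimum is attained, by Lemma \ref{size}. The disks with $\phi_j=0$ remain active, and the minimizer starts the next round. Condition \eqref{slope} is vacuous for $p=d+1$. By the Newton polygon, the vanishing of $\phi_j$ in round $p$ gives \eqref{slope} for the next value of $p$, and gives it for $p=1$ after the last round.

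\smallskip
\noindent\emph{Claim. In each round, for some $M$, a minimizer either contains a fiber or has $\phi_j>0$ for at most $d\tau$ active disks.}
\smallskip

There are at most $1+d(d+1)/2$ rounds. So the claim implies that a fiber appears along the way, or that some disk survives all the rounds. In the latter case $\ord a_l\ge d+1-l\ge1$ for all $l$, and the curve again contains a fiber.

\emph{Step 3: the multiplier.}
Suppose that the claim fails, and let $M\to\infty$. We may assume that the minimizers contain no fiber and have $\phi_j>0$ on the same set of more than $d\tau$ disks. On the other active disks we add $\phi_j=0$ to the local conditions, so that $E$ is smooth.

Displacements in $\mathcal W$ are $o(1/|z|)$ at the centers, so they do not change any $\phi_j$. Enlarge $\mathcal W$ by the polar parts tangent to the local conditions. By Proposition \ref{EL}, there is a multiplier $u$ for $d\Phi+M\sum d\phi_j$. It is holomorphic over $D_j$. Applying \eqref{mult} to a cut-off polar part $v$ over $D_j$ gives
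\begin{equation}\label{residue}
M\,d\phi_j(v)=-\pi\re\sum\Res(uv\,dz),
\end{equation}
where $\pi$ is the number and the sum is over the poles of $v$.

By \eqref{adjoint} and Lemma \ref{size}, Lemma \ref{gap} applies to $\theta u/\Phi'(S)$ with $\rho=\tau$. Some disk $D_j$ with $\phi_j>0$ misses the set $Z$. Let $\Sigma'$ be the union of those components of $\pi^{-1}(D_j)$ on which $u$ has a zero. Then
\begin{equation}\label{bottom}
|u|\le C\Phi'(S)\ \text{ on }\Sigma',\qquad |w|\le CS\ \text{ on }\partial\Sigma',
\end{equation}
with $C$ independent of $M$. We show that this bounds $M$, which is a contradiction.

\emph{Step 4: the first round.}
Since $s_j>0$, the poles in $D_j$ are distinct. Over the $i$-th of them, $w$ has a simple pole at a single point $x_i\in\Sigma$. By \eqref{tangent}, $v\,dz$ may have any simple pole at $x_i$ while $s_j$ stays fixed. So \eqref{residue} gives $u(x_i)=0$. Hence $x_i\in\Sigma'$, and $uw$ is holomorphic on $\Sigma'$. By \eqref{bottom} and the maximum principle, $|uw|\le C$ on $\Sigma'$.

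Now translate the curve near each pole, taking $v\,dz=-z_{j,i}\,dw$ near $x_i$. This has $\dot s_j=1$, and \eqref{residue} gives
\[
M\le C\sum_i|(uw)(x_i)|\le C .
\]

\emph{Step 5: round $p$.}
Call a point over the center of $D_j$ \emph{leading} if $|z^pw|$ has a non-zero limit there. Let $\zeta$ be a local coordinate at a pole of $w$, and let $f$ be any holomorphic germ. Take $v=f\zeta w$ if the point is leading and $v=fw$ otherwise. By \eqref{tangent}, and because $v=o(|z|^{-p})$, this displacement is tangent to \eqref{slope} and has $d\phi_j(v)=0$. So \eqref{residue} shows that $uwz$ is holomorphic over $D_j$ and vanishes at the non-leading points over the center. Since $p>1$, the function $u$ vanishes at the leading points. They therefore lie in $\Sigma'$.

Consider
\[
|u|\,|w|^{1-\beta}|z|^{1-\beta p}=|uwz|\cdot|z^pw|^{-\beta} .
\]
It is subharmonic on $\Sigma'$ away from the central fiber. It is bounded near that fiber: at a non-leading pole of $w$ we have $uwz=O(|z|^{1/d})$ and $\beta p\le1/d$, and at the other points boundedness is immediate. By \eqref{bottom} it is at most $C$ on $\partial\Sigma'$, and hence on all of $\Sigma'$. At each leading point we thus have $|uwz|\le C\phi_j$.

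Finally take $v=w$, for which $d\phi_j(v)=\beta\phi_j$. Then \eqref{residue} gives $M\beta\phi_j\le C\phi_j$. This bounds $M$ and proves the claim.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{braid}]
Take a model, using Lemma \ref{model}. In the affine case $N=0$, and \eqref{weight} determines $n$ and gives $n\ge d\tau$.

In the spherical case, suppose first that $\tau\ge1$. If $N\ge d^4\tau+d$, apply Proposition \ref{split} $d$ times and then Lemma \ref{raise}. This gives a model of type $(n+2,N-d)$ for the same system. Repeating this, we reach $N<d^4\tau+d$. By \eqref{weight},
\[
nd=\frac{k}{d-1}-2N>2d^3\tau-2d,
\]
so $n\ge d\tau$. This last inequality also holds when $\tau=0$. By Lemma \ref{model} we can now lower $n$ to $d\tau$ or $d\tau+1$. The pair $(n,N)$ is then determined by $k$ and by the product of the system.

In both cases, Proposition \ref{hol} gives a polynomial $P$ with the given system. It lies in the vector space defined by $\deg a_l\le N+ln$ and \eqref{linear}. The conditions $\deg a_0=N$, $\deg\delta=k$ and $a_0(q)\ne0$ define a Zariski open subset of this space. That subset is connected, and the system is locally constant on it. This proves uniqueness.

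By Sard's theorem, $P+\theta^dP_1(w)$ satisfies (d) for a generic small polynomial $P_1$ of degree less than $d$. It is the required model.
\end{proof}

We recall the passage to fibrations from \cite[\S1]{ST1}. The hyperelliptic mapping class group modulo the hyperelliptic involution $\iota$ is $\bar B_{2g+2}/\langle\Delta^2\rangle$. A non-separating twist corresponds to a half twist. A separating twist of genus $h$ corresponds to the braid of the germ $G_h$, whose sheets are $z^2,2z^2,\dots,(2h+1)z^2$ and distinct non-zero constants. This germ has $r(G_h)=3$ and exponent sum $4h(2h+1)$. The correspondence respects conjugation. So a hyperelliptic fibration gives a spherical system with $d=2g+2$ and $\tau=3t$, and this system determines the fibration.

If the monodromy fixes a Weierstrass point, we put that point at infinity. Its stabilizer is $B_{2g+1}/\langle\Delta^2\rangle$. We then obtain an affine system with $d=2g+1$ and $\tau=3t$, which again determines the fibration.

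\begin{proof}[Proof of Main Theorem A]
Use the affine system if a Weierstrass point is fixed, and the spherical system otherwise. We have $k\ge\mu\ge2d^5\tau$, so Theorem \ref{braid} gives a polynomial model $P$. Consider the relatively minimal smooth fibration defined by $y^2=P(z,w)$.

Over a simple zero of $\delta$ it has an irreducible Lefschetz fiber. Over a special point, two blow-ups resolve the branch curve, and we get a Lefschetz fiber with a separating vanishing cycle \cite[\S1]{ST1}. By (b), the monodromy at $\infty$ is $\iota^{N+nd}$. It is trivial, since the given Dehn twists have product $1$. Hence $N+nd$ is even and the fiber at $\infty$ is smooth. This holomorphic fibration has the given Hurwitz system.
\end{proof}

\begin{proof}[Proof of Main Theorem B]
The only germ that occurs is $G_1$, so $k=\mu+11t$.

If no Weierstrass point is fixed, then $k=10(N+3n)$ with $N$ even. Thus $10$ divides $k$, and $k$ determines the parity of $n$, which gives the product of the system. If a Weierstrass point is fixed, then $k=20n$ with $n$ even, so $40$ divides $k$. By Theorem \ref{braid} there is at most one fibration of each kind. The two kinds are not isomorphic.

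Conversely, assume the relevant divisibility. Since $\mu>10$ and $\mu\ge6^6t$, we can choose $(n,N)$ as above with $N+n>d\tau$. Choose $a_0$ generically. By interpolation we can choose $a_1,\dots,a_d$ so that (b) and (c) hold and so that they all vanish at one further point. After the perturbation used in the proof of Theorem \ref{braid}, the equation $y^2=P$ defines a fibration with the required singular fibers. All $d$ sheets met at the further point, and a Milnor fiber is connected, so the monodromy is transitive on the sheets. Hence both kinds occur.
\end{proof}

Theorem \ref{braid} also applies to broken fibrations whose higher side has as boundary monodromy a negative power of the twist along the round vanishing cycle. Up to sign, the genus-$1$ systems $T_s$ of \cite{H1} are of this form.

\begin{cor}
Let $m\ge1$ and $\mu\ge2\cdot6^5(3t+m+1)$. Consider genus-$2$ simplified broken Lefschetz fibrations with $\mu$ Lefschetz singularities, $t$ of them separating. Assume that the monodromy of the higher side fixes no Weierstrass point and equals $t_c^{-m}$ along the boundary, where $c$ is the round vanishing cycle. Then the Hurwitz systems of all these higher sides are equivalent.
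\end{cor}

\begin{proof}
Append $t_c^m$ as one labeled entry. It corresponds to a germ with a cluster $w^2=z^m$, for which $r\le m+1$. As in the previous proof, $k$ determines the product of the resulting spherical system. So Theorem \ref{braid} shows that any two such systems are equivalent. The equivalence is induced by a diffeomorphism of the base that fixes the labeled point, and we restrict it to the complementary disk.
\end{proof}

\begin{rem}
Proposition \ref{hol} needs only $n\ge\tau$, which corresponds to a weight of order $d^2\tau$. The larger exponent in Theorem \ref{braid} comes from Proposition \ref{split}, where up to $d\tau$ groups of $d+1$ poles are discarded in each of about $d^2/2$ rounds.
\end{rem}

\begin{conj}
Theorem \ref{braid} holds with $2d^5$ replaced by $Cd^2$, for an absolute constant $C$.
\end{conj}

\end{document}
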